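\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\eper}{\operatorname{per}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\step}[2]{\par\medskip\noindent\underline{{\em Step #1} (#2):}\par\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title[Rearrangement inequalities on flat tori]
{Sharp rearrangement inequalities on flat tori:\\
spectral gap and periodic Gagliardo seminorms}
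\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that in every flat torus, of any dimension and for every $s\in(0,1)$, the sets of half volume with least fractional $s$-perimeter are exactly the slabs orthogonal to a shortest vector of the dual lattice. This is a particular case of a P\'olya-Szeg\H o inequality for the Gagliardo seminorm of functions which are periodic with respect to an arbitrary lattice.

Both results follow from a Riesz type inequality that compares a closed manifold of nonnegative Ricci curvature with the circle having the same first eigenvalue. It gives the fractional Buser inequality with its optimal constant and its cases of equality. The method also shows that $\pi^2/12$ is the optimal constant in P\'olya's inequality between the torsional rigidity and the first eigenvalue of a convex domain.
\end{abstract}

\maketitle

\tableofcontents

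\section{Introduction}

\subsection{The Gagliardo seminorm on flat tori and rearrangements}

This paper is concerned with rearrangement and isoperimetric inequalities for functions and sets which are periodic in all the variables. Let $\Lambda\subset\R^n$ be a lattice of rank $n$ and let $\T:=\R^n/\Lambda$. Given $0<s<1$ and $1\leq p<+\infty$, the Gagliardo seminorm of a $\Lambda$-periodic function $u$ and the fractional perimeter of a $\Lambda$-periodic set $E$ are
\[
[u]^{\Lambda}_{W^{s,p}}:=\left(\int_{\T}dx\int_{\R^n}dy\,\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\right)^{1/p},
\qquad
\PP_s^\Lambda(E):=\frac12[\chi_E]^{\Lambda}_{W^{s,1}}.
\]

For sets which are periodic in a single variable, the analogous perimeter was introduced by D\'avila, del Pino, Dipierro, and Valdinoci \cite{DDDV}. Cabr\'e, Csat\'o, and Mas \cite{CCM} showed that it does not increase under periodic rearrangement, and Csat\'o and Mas \cite{CM} extended this to all the seminorms $W^{s,p}$ and studied the cases of equality. The shape of the minimizers, mainly for large volumes, has been investigated by Bruera \cite{Bruera} and Seo \cite{Seo1,Seo2}. The periodic inequalities of \cite{CCM,CM} rest on the Riesz rearrangement inequality on the circle \cite{BT,FL}. On a rectangular torus that inequality allows one to symmetrize in each variable in turn, but it does not decide between slabs, tubes, and multiply connected competitors. A generic lattice has no reflection symmetry, and then even this first step is unavailable.

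We use a rearrangement which produces functions of one variable only. Let
$\Lambda^*:=\{\xi\in\R^n:\,\xi\cdot z\in2\pi\Z\text{ for all }z\in\Lambda\}$, and call $\xi\in\Lambda^*\setminus\{0\}$ a {\em shortest vector} if it has minimal length. The {\em profile} of a measurable function $u$ on a space of finite measure is the nondecreasing function $\phi_u:(-1,1)\to\R$ such that $\phi_u\circ\cos$, on the circle, has the same distribution as $u$, both measures being normalized. We set
\[
u^{*\xi}(x):=\phi_u(\cos(\xi\cdot x)).
\]
For $n=1$ and $u\geq0$ this is the periodic rearrangement of \cite{CM}. We say that $u$ is {\em admissible} if, up to an additive constant, $\phi_u$ is odd in $(-1,1)$ and concave in $(0,1)$. This condition only involves the distribution of $u$. The two extreme examples are the functions distributed as a cosine and the characteristic functions of sets of half volume.

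\begin{theorem}\label{thm:PS}
Let $n\geq1$, $0<s<1$, $\Lambda\subset\R^n$ be any lattice, and $\xi$ be a shortest vector. Then, for every admissible $\Lambda$-periodic function $u$,
\begin{equation}\label{eq:PS}
[u^{*\xi}]^{\Lambda}_{W^{s,2}}\leq[u]^{\Lambda}_{W^{s,2}}.
\end{equation}
If the right hand side is finite, equality holds if and only if $u$ agrees almost everywhere with a translate of $u^{*\xi'}$ for some shortest vector $\xi'$.
\end{theorem}

Our main result solves the periodic fractional isoperimetric problem at half volume for all lattices.

\begin{theorem}\label{thm:iso}
Let $n$, $s$, $\Lambda$, and $\xi$ be as above, and let $\Sigma_\xi:=\{x\in\R^n:\,\cos(\xi\cdot x)>0\}$. If a $\Lambda$-periodic measurable set $E$ occupies a fraction $\beta\in(0,1)$ of the volume of $\T$, then
\begin{equation}\label{eq:iso}
\PP_s^\Lambda(E)\geq2\min\{\beta,1-\beta\}\,\PP_s^\Lambda(\Sigma_\xi).
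\end{equation}
Equality holds if and only if, up to a null set, $E$ is a translate of $\Sigma_{\xi'}$ for some shortest vector $\xi'$. In particular, these are exactly the minimizers of $\PP_s^\Lambda$ among sets of half volume.
\end{theorem}

For $n\geq2$ some hypothesis on the distribution is needed in Theorem~\ref{thm:PS}. For instance, a small ball has less fractional perimeter than a slab of the same volume. The inequality also fails arbitrarily close to the cosine. Indeed, for $\epsilon>0$ the function $\cos x_1+\epsilon\cos x_2$ is a first eigenfunction of $\R^2/(2\pi\Z)^2$ and its rearrangement is not, so that the rearrangement increases its seminorm.

Let us compare Theorem~\ref{thm:iso} with what is known for the classical perimeter. Slabs are optimal at half volume in the cubic torus by a theorem of Hadwiger \cite{Hadwiger}. Barthe and Maurey \cite{BM} proved it by a comparison with the Gaussian measure, which relies on the product structure. In dimension three the problem has been approached through surfaces of constant mean curvature \cite{HPRR}, and a solution for all volumes in the cubic three-torus has recently been given in \cite{OpenAI}. Bounds for general flat tori can be found in Milman \cite{Milman}. For the fractional perimeter, we do not know of a previous determination of the minimizers of half volume for all $s$, even in the square two-torus.

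\subsection{A general comparison result with the circle}

Our inequalities use only two features of the torus, its curvature and its spectral gap. Let $M$ be a closed connected Riemannian manifold with nonnegative Ricci curvature, let $\lambda_1>0$ be the first nonzero eigenvalue of $-\Delta$, and let $\Sph:=\R/(2\pi\lambda_1^{-1/2}\Z)$ be the circle with this same first eigenvalue. For $f:M\to\R$ we define $f^{*\eper}:\Sph\to\R$ by $f^{*\eper}(x):=\phi_f(\cos(\sqrt{\lambda_1}x))$. We call {\em plane wave} a smooth nonconstant function $\psi$ on $M$ such that
\begin{equation}\label{eq:wave}
\Delta\psi=-\lambda_1\psi\quad\text{and}\quad|\nabla\psi|^2=\lambda_1(1-\psi^2).
\end{equation}
The following is a Riesz rearrangement inequality for the kernel of the resolvent.

\begin{theorem}\label{thm:Riesz}
Let $M$ be as above, $\mu>0$, and $f:M\to\R$ be admissible. Then,
\begin{equation}\label{eq:Riesz}
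\frac1{|M|}\int_Mf\,(\mu-\Delta)^{-1}f\leq\frac1{|\Sph|}\int_{\Sph}f^{*\eper}(\mu-\Delta)^{-1}f^{*\eper}.
\end{equation}
If $f$ is not constant, equality holds if and only if $f=\phi_f\circ\psi$ almost everywhere for some plane wave $\psi$.
\end{theorem}

We will deduce that, for $0<s<1$ and every measurable $E\subset M$,
\begin{equation}\label{eq:Buser}
\int_M\big|(-\Delta)^{s/4}\chi_E\big|^2\geq\frac4{\pi^2}\Big(\sum_{j\geq1\text{ odd}}j^{s-2}\Big)\lambda_1^{s/2}\min\{|E|,|M\setminus E|\}.
\end{equation}
Up to normalization, the left hand side is the fractional perimeter of $E$ in $M$; see \cite{CFS}. Thus, \eqref{eq:Buser} is the fractional version of the inequality of Buser \cite{Buser}. Its constant is attained by every flat torus. The semigroup proofs of Buser's inequality, due to Ledoux \cite{Ledoux} and to De Ponti and Mondino \cite{DM}, give constants which are independent of the dimension but are not attained by the circle.

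Theorem~\ref{thm:Riesz} comes from a weighted inequality for the Dirichlet integral. To state it, rescale $M$ so that $\lambda_1=1$, let $m$ be the multiple of the volume with $m(M)=\pi$, and let $u^*$ be the nondecreasing function on $I:=(-\pi/2,\pi/2)$ which is equimeasurable with $u$.

\begin{theorem}\label{thm:key}
Let $k:\overline I\to(0,+\infty)$ be continuous, even, and nonincreasing in $[0,\pi/2]$, and set $\gamma(t):=k(t)\cos t$. Then, for every $u\in C^1(M)$,
\begin{equation}\label{eq:key}
2\int_Idu^*\,\gamma\leq\int_Mdm\,|\nabla u|^2+\int_Idt\,\gamma^2.
\end{equation}
If equality holds, then $u$ is an increasing function of a plane wave.
\end{theorem}

If $u\mapsto u^*$ decreased the Dirichlet integral, \eqref{eq:key} would be obvious for every weight $\gamma$. The examples above show that it does not. For $k\equiv1$, however, \eqref{eq:key} follows from the Poincar\'e inequality. To prove the theorem we reduce it to the truncated weights $\chi_{(-T,T)}\cos$, and we show that the optimal constant satisfies a differential inequality in $T$, which can be integrated from $T=\pi/2$. The differential inequality is obtained from a pointwise gradient bound for the extremal functions, in the spirit of Modica \cite{Modica}. The main difficulty is that an extremal function need not have a symmetric distribution. We therefore compare it with a one-dimensional model having an unknown drift, an idea that Kr\"oger \cite{Kroger} and Bakry and Qian \cite{BQ} used for eigenfunctions. Lemma~\ref{lem:1d} then gives the required estimate for every value of the drift.

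With Dirichlet boundary conditions there is no drift, and the same proof settles a problem in shape optimization. Let $\lambda_D(\Omega)$ be the first Dirichlet eigenvalue of a bounded open set $\Omega\subset\R^n$, and let $\Tor(\Omega):=\sup_{u\in H^1_0(\Omega)}\int_\Omega(2u-|\nabla u|^2)$ be its torsional rigidity. P\'olya's inequality $\lambda_D(\Omega)\Tor(\Omega)\leq|\Omega|$ (see \cite{PS}) cannot be improved among all open sets \cite{BFNT}. Van den Berg, Buttazzo, and Pratelli \cite{BBP} conjectured that the optimal constant for convex sets is $\pi^2/12$. Ba\~nuelos and Mariano \cite{BaMa} proved it for triangles and rectangles, and we are not aware of a proof in general.

\begin{theorem}\label{thm:Polya}
Let $\Omega\subset\R^n$ be a bounded domain which is either convex, or smooth with nonnegative mean curvature. Then $\lambda_D(\Omega)\Tor(\Omega)\leq\frac{\pi^2}{12}|\Omega|$, and the constant is optimal for every $n$.
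\end{theorem}

Three questions are not answered here. We do not determine the minimizers of $\PP_s^\Lambda$ for $\beta\neq1/2$. For $p\neq2$ we only obtain \eqref{eq:PS} for admissible functions taking two values. Finally, we do not know whether the resolvent can be replaced by the heat semigroup in Theorem~\ref{thm:Riesz}.

\section{Some preliminaries on rearrangements}\label{sec:prelim}

Until the end of Section~\ref{sec:Gagliardo}, $M$ is a closed connected manifold with nonnegative Ricci curvature. Our statements are invariant under scaling, and in all the proofs we assume that $\lambda_1=1$. Integrals over $M$ are taken from now on with respect to $m$.

For a measurable function $u:M\to\R$ we set
\[
r_u(z):=m(\{u<z\})-\frac\pi2\quad\text{for }z\in\R,\qquad u^*(t):=\sup\{z:\,r_u(z)\leq t\}\quad\text{for }t\in I.
\]
Then $u^*(t)=\phi_u(\sin t)$ almost everywhere. Hence, if we identify the even functions on $\Sph$ with functions on $I$, then $u^{*\eper}$ corresponds to $u^*$ and the Laplacian of $\Sph$ to the Neumann Laplacian of $I$. We will use the classical inequalities
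\begin{equation}\label{eq:HL}
\int_Muv\leq\int_Iu^*v^*\quad\text{and}\quad\int_I|u^*-v^*|\leq\int_M|u-v|.
\end{equation}

Suppose that $u$ is continuous with range $[a,b]$. Since $M$ is connected, $r_u$ is increasing in $[a,b]$. Therefore, $u^*$ extends continuously to $\overline I$, we have $u^*(r_u(z))=z$ in $[a,b]$, and the Stieltjes measure $du^*$ is the image under $r_u$ of the Lebesgue measure of $[a,b]$.

For a Lipschitz function $\gamma$ on $\overline I$ which vanishes at $\pm\pi/2$, and for $u\in L^1(M)$, we define
\begin{equation}\label{eq:L}
L_\gamma(u):=\int_\R dz\,\gamma(r_u(z))=-\int_Idt\,\gamma'u^*,
\end{equation}
where the equality follows from Fubini's theorem. If $u$ is continuous, then $L_\gamma(u)=\int_Idu^*\,\gamma$. The functional $L_\gamma$ is unchanged by adding constants to $u$, and it is Lipschitz in $L^1(M)$ by \eqref{eq:HL}. If $u$ is continuous and $G$ is Lipschitz and nondecreasing, then $(G\circ u)^*=G\circ u^*$ and
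\begin{equation}\label{eq:chain}
L_\gamma(G\circ u)=\int_\R dz\,\gamma(r_u(z))G'(z).
\end{equation}

The first lemma will be used in the cases of equality.

\begin{lemma}\label{lem:wave}
\begin{itemize}
\item[$(i)$] If $\psi$ is a plane wave, then $F\circ\sin\mapsto F\circ\psi$ is an isometry from $L^2(I)$ into $L^2(M)$ which intertwines the Neumann Laplacian of $I$ and the Laplacian of $M$.
\item[$(ii)$] The plane waves of a flat torus are the functions $\cos(\xi\cdot x+c)$, where $\xi$ is a shortest vector and $c\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C_j$ be the Chebyshev polynomials. The functions $C_j\circ\sin$, $j\geq0$, form a basis of Neumann eigenfunctions of $I$, with eigenvalues $j^2$. By \eqref{eq:wave},
\[
\Delta(C_j\circ\psi)=(1-\psi^2)C_j''(\psi)-\psi C_j'(\psi)=-j^2C_j(\psi).
\]
In particular $\int_MC_j(\psi)=0$ for $j\geq1$. Thus, $\psi$ and $\sin$ have the same moments, and hence the same distribution. This proves $(i)$.

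In a flat torus, $\lambda_1=|\xi|^2$ for a shortest vector $\xi$, and the functions in $(ii)$ are plane waves. Conversely, let $\psi$ be a plane wave. Near a point where $|\psi|<1$, the function $\rho:=\arcsin\psi$ satisfies $|\nabla\rho|=1$ and $\Delta\rho=0$. Hence $|\nabla^2\rho|^2=\frac12\Delta|\nabla\rho|^2=0$. By analyticity, $\psi=\cos(\xi\cdot x+c)$ in $\R^n$ with $|\xi|=1$, and $\xi\in\Lambda^*$ by periodicity.
\end{proof}

The second lemma links admissible functions with the weights of Theorem~\ref{thm:key}.

\begin{lemma}\label{lem:model}
Let $\phi\not\equiv0$ be odd and nondecreasing in $(-1,1)$ and concave in $(0,1)$. Let $\mu>0$, and let $V$ solve $-V''+\mu V=\phi\circ\sin$ in $I$ with $V'(\pm\pi/2)=0$. Then $V'(t)=k(t)\cos t$, where $k$ satisfies the hypotheses of Theorem~\ref{thm:key}.
\end{lemma}

\begin{proof}
Note that $\phi$ is bounded and that $V$ is odd, so that $k:=V'/\cos$ is even and continuous in $I$. Assume first that $\phi$ is a polynomial. Expanding it in Chebyshev polynomials, we find that $V=\Phi\circ\sin$ for an odd polynomial $\Phi$ such that $-(1-z^2)\Phi''+z\Phi'+\mu\Phi=\phi$. Then $\Psi:=\Phi''$ satisfies $\Psi(0)=0$ and
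\[
-(1-z^2)\Psi''+5z\Psi'+(\mu+4)\Psi=\phi''\leq0\quad\text{in }[0,1].
\]
The left hand side would be positive at a positive maximum of $\Psi$ in $(0,1]$, including $z=1$. Hence $\Psi\leq0$, and $k=\Phi'\circ\sin$ is nonincreasing in $[0,\pi/2)$.

A general $\phi$ is a bounded pointwise limit of functions $z\mapsto\int_0^zd\zeta\,B(\zeta^2)$ with $B$ continuous, nonnegative, and nonincreasing in $[0,1]$. Using Bernstein polynomials, $B$ can be taken to be a polynomial. The corresponding functions $V'$ converge uniformly, and thus the monotonicity of $k$ persists.

Finally, as $t\uparrow\pi/2$, $k(t)$ tends to $-\lim_{t\uparrow\pi/2}V''(t)=\sup\phi-\mu V(\pi/2)$. This number is positive because $\mu V(\pi/2)$ is an average of $\phi\circ\sin$ against a positive probability density.
\end{proof}

\section{A weighted inequality for the Dirichlet integral}\label{sec:key}

In this section we prove Theorem~\ref{thm:key}. We need two lemmas. The first one is the gradient bound. It makes no assumption on the nonlinearity, and the role of the drift $h$ is to make the bound small at both ends of the range of the solution.

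\begin{lemma}\label{lem:grad}
Let $g\in C^\infty(\R)$, let $v\in C^\infty(M)$ be a nonconstant solution of $\Delta v=g(v)$ with range $[a,b]$, and let $\delta>0$. Then, there exist $h\in\R$ and a nonnegative function $Q\in C^1([a,b])$ such that
\begin{equation}\label{eq:grad}
Q'=2g-2h\sqrt Q,\qquad Q(a)=\delta,\qquad Q(b)=0,\qquad|\nabla v|^2\leq Q(v)\quad\text{in }M.
\end{equation}
\end{lemma}

\begin{proof}
Let us say that $h\in\R$ is {\em good} if the solution of $W'=g/W-h$ with $W(a)=\sqrt\delta$ exists and is positive in $[a,b]$, and $|\nabla v|<W(v)$ in $M$. The good values form an open set. If $h\leq-K-\delta^{-1/2}\max_{[a,b]}|g|$ with $K>0$, then $W(z)\geq\sqrt\delta+K(z-a)$. Since $|\nabla v|<\sqrt\delta$ wherever $v$ is close to $a$, such an $h$ is good when $K$ is large. On the other hand, every good $h$ satisfies
\[
2h\int_a^bW<\delta+2\int_a^bg\quad\text{and}\quad\int_a^bW\geq\kappa(v):=\int_a^bdz\,\max_{\{v=z\}}|\nabla v|>0.
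\]
Thus, the good values have a finite supremum, which we call $h$. Along a sequence of good values tending to $h$, the functions $W^2$ are uniformly bounded and uniformly Lipschitz. A subsequence converges to a function $Q\geq0$ which satisfies \eqref{eq:grad}, except perhaps for the condition $Q(b)=0$.

We claim that $Q>0$ in $(a,b)$. If $Q(z_0)=0$ at an interior point, then $Q'(z_0)=0$ and hence $g(z_0)=0$. The equation shows that $q_\rho:=\max_{|z-z_0|\leq\rho}Q(z)$ satisfies $q_\rho\leq C\rho^2+C\rho\sqrt{q_\rho}$. Therefore $q_\rho\leq C\rho^2$, which gives $|\nabla v|\leq C|v-z_0|$ in $M$. Gronwall's lemma, along paths issuing from a point where $v=z_0$, yields $v\equiv z_0$. This contradiction proves the claim.

Suppose now that $Q(b)>0$. Then $W:=\sqrt Q$ is smooth and positive in $[a,b]$, and differentiating its equation we get $W^2W''+gW'=g'W$. Set $P:=|\nabla v|-W(v)\leq0$. Since the supremum of an open set does not belong to it, $h$ is not good, and thus the closed set $\{P=0\}$ is not empty. Near this set $\nabla v\neq0$, and Bochner's formula, the curvature assumption, and $|\nabla|\nabla v||\leq|\nabla^2v|$ give $\Delta|\nabla v|\geq g'(v)|\nabla v|$. Hence,
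\[
\Delta P\geq g'(v)|\nabla v|-W''(v)|\nabla v|^2-W'(v)g(v)=\Big(g'(v)-W''(v)\big(|\nabla v|+W(v)\big)\Big)P.
\]
By the strong maximum principle $\{P=0\}$ is also open, so that $P\equiv0$. This is absurd at a maximum point of $v$. Therefore $Q(b)=0$.
\end{proof}

The second lemma is an estimate which is uniform in the drift. We use the odd function
\[
\sigma(t):=\int_0^td\tau\,\cos^2\tau=\frac12(t+\sin t\cos t).
\]

\begin{lemma}\label{lem:1d}
Let $0<S<\pi/2$, $h\geq0$, and $\theta:[-S,S]\to[0,1]$ be measurable. Let $y$ be a positive Lipschitz function such that
\begin{equation}\label{eq:y}
y'=h\theta-(1-\theta)\,y\tan t\quad\text{a.e. in }(-S,S),
\end{equation}
and set $Y:=y(0)+hS$. Then $y(S)\leq Y$ and
\begin{equation}\label{eq:1d}
\int_{-S}^Sdt\,\frac{\theta\cos^2t}{y^2}\leq\sigma(S)\Big(\frac1{y(-S)^2}+\frac1{Y^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We treat separately the two halves of the interval.

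\step{1}{the right half}
In $(0,S)$ we have $y'\leq h$, and hence $y(S)\leq Y$. Let $\zeta:=y/\cos t$ and $\tau(t):=\int_0^t\theta\in[0,t]$. From \eqref{eq:y} we get $\zeta'=\theta(h/\cos t+\zeta\tan t)$, and thus
\[
(\zeta\cos\tau)'=\theta\Big(h\frac{\cos\tau}{\cos t}+\zeta\cos\tau\,(\tan t-\tan\tau)\Big)\geq h\theta.
\]
It follows that $\zeta\cos\tau\geq y(0)+h\tau$ and, changing variables,
\[
\int_0^Sdt\,\frac{\theta}{\zeta^2}\leq\int_0^Sd\tau\,\frac{\cos^2\tau}{(y(0)+h\tau)^2}.
\]
Therefore, it is enough to prove \eqref{eq:1d} when $\theta=1$ and $y(t)=y(0)+ht$ in $(0,S)$. We assume this from now on. Dividing $y$ and $h$ by $y(-S)$, we also assume that $y(-S)=1$. Now $y'\geq h\theta$ and $y\geq1$ in all of $(-S,S)$.

\step{2}{the case $h\sigma(S)\geq1$}
The left hand side of \eqref{eq:1d} is at most $h^{-1}\int_{-S}^Sy'/y^2\leq1/h\leq\sigma(S)$.

\step{3}{the case $h\sigma(S)<1$}
Set
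\[
e(t):=1-(1-\theta(t))\cos^2t\quad\text{and}\quad\ell(t):=1+h\int_{-S}^te.
\]
In $(-S,0)$ we have $y\geq1>h\sigma(S)\geq h|\sin t|\cos t$, so that \eqref{eq:y} gives $y'\geq h\theta+h(1-\theta)\sin^2t=he$. In $(0,S)$ we have $e=1$ and $y'=he$. Thus, $y-\ell$ is nonnegative, and it is constant in $[0,S]$. Consequently,
\[
\int_{-S}^0dt\,\frac{\theta\cos^2t}{y^2}+\int_0^Sdt\,\Big(\frac1{y(t)^2}-\frac1{y(S)^2}\Big)\cos^2t
\]
does not decrease if $y$ is replaced by $\ell$. Since \eqref{eq:1d} states that this quantity is at most $\sigma(S)$, it suffices to show that
\begin{equation}\label{eq:ell}
\int_{-S}^Sdt\,\frac{\theta\cos^2t}{\ell^2}\leq\sigma(S)\big(1+\ell(S)^{-2}\big).
\end{equation}

Let $\vartheta(t):=\int_t^Se\big/\int_{-S}^Se$. Then $\ell=\vartheta+(1-\vartheta)\ell(S)$ and, by convexity, $\ell^{-2}\leq\ell(S)^{-2}+\vartheta\,(1-\ell(S)^{-2})$. As $\int_{-S}^S\theta\cos^2\leq2\sigma(S)$ and $\ell(S)\geq1$, \eqref{eq:ell} will follow from $\int_{-S}^S\vartheta\theta\cos^2\leq\sigma(S)$. To verify this, set $J(t):=\int_{-S}^t(1-e)\geq0$. Since $\theta\cos^2=\cos^2-(1-e)$, Fubini's theorem gives
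\[
\Big(\int_{-S}^Se\Big)\Big(\int_{-S}^S\vartheta\theta\cos^2-\sigma(S)\Big)=\int_{-S}^Se\sigma-\int_{-S}^SeJ.
\]
The right hand side is nonpositive because, $\sigma$ being odd,
\[
\int_{-S}^Se\sigma=\int_{-S}^0(1-e)|\sigma|\leq SJ(0)=\int_0^SeJ.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
We proceed in six steps. Fix $T_0\in(0,\pi/2)$ and $N>\max\{1,1/T_0\}$. For $T\in[T_0,\pi/2]$ define
\[
\gamma_T(t):=\min\{\cos t,\,N(T-|t|)_+\},\qquad R_N(T):=\sup_{u\in H^1(M)}\Big(2L_{\gamma_T}(u)-\int_M|\nabla u|^2\Big).
\]
The function $R_N$ is finite and nondecreasing. It is positive, as one sees by testing with a small multiple of the distance to a point. Moreover, $\gamma_{\pi/2}=\cos$. For every $u\in H^1(M)$ with zero mean we have
\begin{equation}\label{eq:Poincare}
\int_M|\nabla u|^2+\frac\pi2-2L_{\cos}(u)=\int_M\big(|\nabla u|^2-u^2\big)+\int_Idt\,(u^*-\sin t)^2\geq0,
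\end{equation}
because $\lambda_1=1$. Hence $R_N(\pi/2)\leq\pi/2=2\sigma(\pi/2)$.

In Steps 1 to 3 we fix $T\in[T_0,\pi/2)$. We denote by $S\in(0,T)$ the solution of $\cos S=N(T-S)$. Thus $T-S\leq1/N$, and $\gamma_T$ equals $\cos t$ for $|t|\leq S$ and $N(T-|t|)$ for $S\leq|t|\leq T$.

\step{1}{a maximizer with a gradient bound}
We claim that $R_N(T)$ is attained by a nonconstant function $v\in C^1(M)$, with range $[a,b]$, for which there are $h\geq0$ and a Lipschitz function $Q\geq0$ on $[a,b]$ such that
\begin{equation}\label{eq:Q}
Q'=2\gamma_T'\circ r_v-2h\sqrt Q\ \text{ a.e.},\qquad Q(a)=Q(b)=0,\qquad|\nabla v|^2\leq Q(v).
\end{equation}

Since $L_{\gamma_T}$ is not differentiable, we regularize it. For small $\epsilon>0$, let $\gamma^\epsilon\in C_c^\infty(I)$ be a standard mollification of $\gamma_T$. Let $H_\epsilon$ be smooth and nondecreasing, equal to $0$ in $(-\infty,-\epsilon]$ and to $1$ in $[\epsilon,+\infty)$. Set
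\[
r^\epsilon_u(z):=\int_MH_\epsilon(z-u)-\frac\pi2,\qquad L^\epsilon(u):=\int_\R dz\,\gamma^\epsilon(r_u^\epsilon(z)).
\]
Observe that $L^\epsilon(u)$ is the value of $L_{\gamma^\epsilon}$ at the function $(x,\zeta)\mapsto u(x)+\zeta$ on $M\times\R$, with the measure $dm\,H_\epsilon'(\zeta)d\zeta$. By \eqref{eq:HL} and \eqref{eq:L}, $L^\epsilon$ is $N$-Lipschitz in $L^1(M)$ and
\[
|L^\epsilon(u)-L_{\gamma_T}(u)|\leq\pi N\epsilon+\|(\gamma^\epsilon)'-\gamma_T'\|_{L^2(I)}\|u\|_{L^2(M)}.
\]
The functional $2L^\epsilon(u)-\int_M|\nabla u|^2$ is invariant under the addition of constants, and the direct method gives a maximizer $v_\epsilon$ with zero mean. It solves
\[
\Delta v_\epsilon=g_\epsilon(v_\epsilon),\quad\text{where}\quad g_\epsilon(\zeta):=\int_\R dz\,(\gamma^\epsilon)'(r^\epsilon_{v_\epsilon}(z))H_\epsilon'(z-\zeta).
\]
The function $g_\epsilon$ is smooth and $|g_\epsilon|\leq N$. Thus, the functions $v_\epsilon$ are smooth and, along a sequence $\epsilon\downarrow0$, they converge in $C^1(M)$ to a function $v$ which attains $R_N(T)$. Since $R_N(T)>0$, $v$ is not constant.

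Let $h_\epsilon$ and $Q_\epsilon$ be given by Lemma~\ref{lem:grad} applied to $v_\epsilon$ with $\delta=\epsilon$. Integrating the equation over the range of $v_\epsilon$, we find $2h_\epsilon\int\sqrt{Q_\epsilon}=\epsilon+2\int g_\epsilon$. We also have $\int\sqrt{Q_\epsilon}\geq\kappa(v_\epsilon)$, which is bounded away from zero because $v_\epsilon$ converges in $C^1$ to a nonconstant function. Hence the numbers $h_\epsilon$ are bounded and the functions $Q_\epsilon$ are uniformly Lipschitz. Along a subsequence, they converge to some $h$ and $Q$.

Moreover, $g_\epsilon(z)\to\gamma_T'(r_v(z))$ at every $z\in(a,b)$ such that $r_v$ is continuous at $z$ and $r_v(z)\notin\{\pm S,\pm T\}$. As $r_v$ is increasing in $(a,b)$, only countably many points are excluded. Dominated convergence now gives \eqref{eq:Q}. If $h<0$, we replace $v$, $h$, and $Q(z)$ by $-v$, $-h$, and $Q(-z)$, which is possible because $\gamma_T$ is even.

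\step{2}{reduction to an ordinary differential equation}
Let $a\leq z_1<z_2\leq b$. We compare $v$ with $G\circ v$, where $G'=1+\tau\chi_{(z_1,z_2)}$ and $|\tau|<1$. Using \eqref{eq:chain} and differentiating at $\tau=0$, we obtain
\begin{equation}\label{eq:flux}
\int_{z_1}^{z_2}dz\,\gamma_T(r_v(z))=\int_{\{z_1<v<z_2\}}|\nabla v|^2.
\end{equation}
We draw three conclusions. First, the choice $(z_1,z_2)=(a,b)$ gives
\begin{equation}\label{eq:R}
R_N(T)=\int_Idv^*\,\gamma_T.
\end{equation}
Second, the right hand side of \eqref{eq:flux} is always positive, since the truncation of $v$ between $z_1$ and $z_2$ is not constant. Hence $|r_v|<T$ in $(a,b)$. Third, set $q:=Q\circ v^*$ and take $z_i=v^*(t_i)$ with $-S\leq t_1<t_2\leq S$. From \eqref{eq:Q}, \eqref{eq:flux}, and equimeasurability we get
\[
\int_{t_1}^{t_2}dv^*\cos t\leq\int_{t_1}^{t_2}dt\,q.
\]
Thus, $v^*$ is Lipschitz in $[-S,S]$ and $0\leq(v^*)'\cos t\leq q$.

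Integrating the equation in \eqref{eq:Q} between $v^*(t_1)$ and $v^*(t_2)$, we see that
\[
q'=-2\big(\sin t+h\sqrt q\,\big)(v^*)'\quad\text{a.e. in }(-S,S).
\]
In particular $|q'|\leq Cq$, so that either $q\equiv0$ or $q>0$ in $[-S,S]$. In the first case $v^*$ is constant in this interval. In the second one we define
\[
y:=\frac{\cos t}{\sqrt q},\qquad\theta:=\frac{(v^*)'\cos t}{q}\in[0,1].
\]
Then $y'=-y\tan t+\theta y(\sin t+h\sqrt q)/\cos t$, which is \eqref{eq:y}. Since $(v^*)'\cos t=\theta\cos^2t/y^2$, Lemma~\ref{lem:1d} gives
\begin{equation}\label{eq:middle}
\int_{-S}^Sdv^*\cos t\leq\sigma(S)\Big(\frac1{y(-S)^2}+\frac1{Y^2}\Big),\quad\text{where }Y\geq\max\{y(S),hS\}.
\end{equation}

\step{3}{the two boundary layers}
Let $a_1:=v^*(-S)$ and $b_1:=v^*(S)$, and set
\[
A_-:=2N(a_1-a),\qquad A_+:=2N(b-b_1).
\]
In $(a,a_1)$ we have $-T<r_v<-S$, and hence $Q'=2N-2h\sqrt Q\leq2N$. In $(b_1,b)$ we have $S<r_v<T$, and hence $Q'=-2N-2h\sqrt Q<0$. Since $Q(a)=Q(b)=0$, it follows that
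\[
Q(a_1)\leq A_-\quad\text{and}\quad Q(b_1)\leq A_+\Big(1+\frac hN\sqrt{Q(b_1)}\Big).
\]
Assume that $q>0$ in $[-S,S]$. The first inequality reads $\cos^2S/y(-S)^2\leq A_-$. As for the second one, note that $\sqrt{Q(b_1)}=\cos S/y(S)\geq\cos S/Y$, that $x\mapsto x^2/(1+hx/N)$ is increasing for $x\geq0$, and that $h/Y\leq1/S$. Therefore,
\[
\frac{\cos^2S}{Y^2}\leq\Big(1+\frac1{NS}\Big)A_+.
\]
The set $\{|t|>S\}$ contributes at most $(A_-+A_+)/(2N)$ to \eqref{eq:R}, because $\gamma_T\leq1$. Together with \eqref{eq:middle}, this yields
\begin{equation}\label{eq:RA}
R_N(T)\leq B_N(T)(A_-+A_+),\quad\text{where}\quad B_N(T):=\frac{\sigma(S)}{\cos^2S}\Big(1+\frac1{NS}\Big)+\frac1{2N}.
\end{equation}
If $q\equiv0$ in $[-S,S]$, then \eqref{eq:RA} also holds, since this interval does not contribute to \eqref{eq:R}.

\step{4}{the differential inequality}
Let $T\in(T_0,\pi/2)$ be a point of differentiability of $R_N$, and let $v$ be as above. For $T'>T$ we have
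\[
R_N(T')-R_N(T)\geq2\int_Idv^*\,(\gamma_{T'}-\gamma_T).
\]
The integrand is nonnegative, and $(\gamma_{T'}-\gamma_T)/(T'-T)\to N$ in $\{S<|t|<T\}$ as $T'\downarrow T$. Fatou's lemma gives $R_N'(T)\geq A_-+A_+$. Hence $(\log R_N)'\geq1/B_N$ almost everywhere, by \eqref{eq:RA}. Since $\log R_N$ is nondecreasing, we deduce that
\[
R_N(T_0)\leq2\sigma(\pi/2)\exp\Big(-\int_{T_0}^{\pi/2}\frac{dT}{B_N(T)}\Big).
\]
As $N\uparrow+\infty$, $1/B_N$ converges pointwise to $\sigma'/\sigma$. Using Fatou's lemma once more, we arrive at
\begin{equation}\label{eq:trunc}
\limsup_{N\uparrow+\infty}R_N(T_0)\leq2\sigma(T_0)=\int_{-T_0}^{T_0}dt\,\cos^2t.
\end{equation}
This holds for every $T_0\in(0,\pi/2)$, and also for $T_0=\pi/2$ by \eqref{eq:Poincare}.

\step{5}{proof of the inequality}
Let $k$, $\gamma$, and $u$ be as in the statement, and write $r:=r_u$. For $T\in(0,\pi/2]$, let $G_T$ be a primitive of $\chi_{\{|r|<T\}}/(k\circ r)$. We test $R_N(T)$ with $G_T\circ u$ and let $N\uparrow+\infty$. By \eqref{eq:chain}, \eqref{eq:trunc}, and monotone convergence,
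\[
\Theta(T):=\int_M\frac{\chi_{\{|r(u)|<T\}}}{k(r(u))^2}|\nabla u|^2+\int_{-T}^Tdt\,\cos^2t-2\int_{\{|r|<T\}}dz\,\frac{\cos r(z)}{k(r(z))}\geq0.
\]
By the hypotheses on $k$, there is a finite measure $\nu\geq0$ on $(0,\pi/2]$ such that $k(t)^2=\nu((|t|,\pi/2])$ for $t\in I$. Note also that $|r(u)|<\pi/2$ except perhaps at the extrema of $u$, where $\nabla u=0$. Fubini's theorem then gives
\[
0\leq\int_{(0,\pi/2]}d\nu\,\Theta=\int_M|\nabla u|^2+\int_Idt\,\gamma^2-2\int_Idu^*\,\gamma,
\]
which is \eqref{eq:key}.

\step{6}{case of equality}
The measure $\nu$ has an atom of mass $k(\pi/2)^2>0$ at $\pi/2$. Thus, equality in \eqref{eq:key} forces $\Theta(\pi/2)=0$. Choose the additive constant in $G_{\pi/2}$ so that $\psi:=G_{\pi/2}\circ u$ has zero mean. Then $\psi$ gives equality in \eqref{eq:Poincare}. Therefore $\Delta\psi=-\psi$ and $\psi^*=\sin$, and the range of $\psi$ is $[-1,1]$.

We apply Lemma~\ref{lem:grad} to $\psi$ with $g(z)=-z$. Integrating the equation over $[-1,1]$ shows that $h>0$, and hence $Q(z)\leq\delta+1-z^2$. Letting $\delta\downarrow0$ we get $|\nabla\psi|^2\leq1-\psi^2$. Both sides have integral $\pi/2$, so that they coincide and $\psi$ is a plane wave. Finally, $G_{\pi/2}$ is increasing on the range of $u$, and thus $u$ is an increasing function of $\psi$.
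\end{proof}

\section{The Riesz inequality for the resolvent}\label{sec:Riesz}

We now deduce Theorem~\ref{thm:Riesz}. The weight in Theorem~\ref{thm:key} will be the derivative of the potential of the rearranged function.

\begin{proof}[Proof of Theorem~\ref{thm:Riesz}]
Adding a constant to $f$ changes both sides of \eqref{eq:Riesz} by the same amount. We may thus assume that $\phi:=\phi_f$ is odd and not identically zero. Let $V$ be as in Lemma~\ref{lem:model} and set $u:=(\mu-\Delta)^{-1}f$. Since $f$ is bounded, $u\in C^1(M)$. We have to prove that $\int_Mfu\leq\int_If^*V$.

We use \eqref{eq:HL} and Theorem~\ref{thm:key} with $\gamma=V'$. As $\int_Idu^*\,V'=\int_I(f^*-\mu V)u^*$, we obtain
\[
\begin{split}
\int_Mfu&=\int_M\big(2fu-\mu u^2-|\nabla u|^2\big)\\
&\leq\int_I\big(2f^*u^*-\mu(u^*)^2-2(f^*-\mu V)u^*+(V')^2\big)\\
&=\int_I\big(\mu V^2+(V')^2\big)-\mu\int_I(u^*-V)^2=\int_If^*V-\mu\int_I(u^*-V)^2.
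\end{split}
\]
This proves \eqref{eq:Riesz}. If equality holds, then $u^*=V$ and there is equality in \eqref{eq:key}. Hence $u$ is an increasing function of a plane wave $\psi$. Since $\psi^*=\sin$, we must have $u=V(\arcsin\psi)$. Lemma~\ref{lem:wave}~$(i)$ then gives $f=(\mu-\Delta)u=\phi\circ\psi$. Conversely, the same lemma shows that $\phi\circ\psi$ gives equality for every plane wave $\psi$.
\end{proof}

To reach sets of arbitrary volume, we introduce
\[
K_\mu:=\mu(\mu-\Delta)^{-1},\qquad\DD_\mu(f):=\int_Mf(f-K_\mu f),\qquad\II_\mu(w):=\inf_{m(E)=w}\DD_\mu(\chi_E).
\]
The next lemma is a nonlocal counterpart of the concavity of the isoperimetric profile, a property which goes back to Bavard and Pansu \cite{BP}. We use a theorem of von Renesse and Sturm \cite{RS}: if the Ricci curvature is nonnegative, the heat kernel measures at time $t$ issuing from $x$ and $x'$ admit a coupling concentrated on the pairs of points at distance at most $\operatorname{dist}(x,x')$. In a flat torus this coupling is a translation. Since $K_\mu=\mu\int_0^{+\infty}dt\,e^{-\mu t}e^{t\Delta}$, for every closed set $E$ we get
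\begin{equation}\label{eq:coupling}
K_\mu\chi_{E_\rho}(x)\geq K_\mu\chi_E(x')\quad\text{if }\operatorname{dist}(x,x')\leq\rho,\quad\text{where }E_\rho:=\{\operatorname{dist}(\cdot,E)\leq\rho\}.
\end{equation}

\begin{lemma}\label{lem:concave}
The function $\II_\mu$ is concave in $(0,\pi)$. As a consequence,
\[
\II_\mu(w)\geq\frac2\pi\min\{w,\pi-w\}\,\II_\mu(\pi/2).
\]
\end{lemma}

\begin{proof}
Fix $w\in(0,\pi)$. The functional $\int_MfK_\mu f$ is weakly continuous and strictly convex on the set $\{0\leq f\leq1,\ \int_Mf=w\}$. Hence it attains its maximum, and it does so at an extreme point $\chi_E$. Then $\DD_\mu(\chi_E)=\II_\mu(w)$. Let $u:=K_\mu\chi_E$, which belongs to $W^{2,2}\cap C^1$ and satisfies $0<u<1$. By convexity, $\chi_E$ also maximizes $\int_Mfu$ on the same set. Therefore, $\{u>c\}\subset E\subset\{u\geq c\}$ up to null sets for some $c$. Almost everywhere in $\{u=c\}$ we have $\Delta u=0$, that is, $\chi_E=u\in(0,1)$. Thus $\{u=c\}$ is a null set, and we may take $E=\{u\geq c\}$.

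Let $d:=\operatorname{dist}(\cdot,E)$. Its positive level sets are null, since $|\nabla d|=1$ almost everywhere outside $E$. Using the symmetry of the kernel of $K_\mu$, and \eqref{eq:coupling} with $x'\in E$ a nearest point to $x$, we get
\[
\int_{E_\rho}K_\mu\chi_{E_\rho}-\int_EK_\mu\chi_E=2\int_{E_\rho\setminus E}dm(x)\,K_\mu\chi_{E_{d(x)}}(x)\geq2c\,m(E_\rho\setminus E).
\]
As $m(E_\rho)$ takes every value in $[w,\pi]$, this shows that
\[
\II_\mu(w')\leq\II_\mu(w)+(1-2c)(w'-w)
\]
for $w'\geq w$. The quantity $\DD_\mu(\chi_E)$ is unchanged by taking complements. Hence the same argument, applied to $\{1-u\geq1-c\}$, gives this inequality for $w'\leq w$. We have found a supporting line at every point, and thus $\II_\mu$ is concave. The last statement follows because $\II_\mu\geq0$.
\end{proof}

\section{Rearrangements and Gagliardo seminorms on flat tori}\label{sec:Gagliardo}

For $0<\alpha<1$ and $f\in L^2(M)$, let $\EE_\alpha(f)\in[0,+\infty]$ be the mean value over $M$ of $|(-\Delta)^{\alpha/2}f|^2$. We use the same notation on $\Sph$. The following result contains Theorems~\ref{thm:PS} and~\ref{thm:iso}, as well as \eqref{eq:Buser}.

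\begin{theorem}\label{thm:frac}
Let $M$ be a closed connected Riemannian manifold with nonnegative Ricci curvature, and let $0<s<1$.
\begin{itemize}
\item[$(i)$] If $f$ is admissible, then $\EE_s(f^{*\eper})\leq\EE_s(f)$. If $0<\EE_s(f)<+\infty$, equality holds if and only if $f=\phi_f\circ\psi$ almost everywhere for some plane wave $\psi$.
\item[$(ii)$] If $E\subset M$ is measurable and $\beta:=|E|/|M|\in(0,1)$, then
\[
\EE_{s/2}(\chi_E)\geq\frac4{\pi^2}\Big(\sum_{j\geq1\text{ odd}}j^{s-2}\Big)\lambda_1^{s/2}\min\{\beta,1-\beta\}.
\]
Equality holds if and only if $E=\{\psi>0\}$ up to a null set, for some plane wave $\psi$.
\end{itemize}
\end{theorem}

\begin{proof}
From the identity $\lambda^\alpha=\frac{\sin(\pi\alpha)}{\pi}\int_0^{+\infty}d\mu\,\mu^{\alpha-1}\frac{\lambda}{\lambda+\mu}$ we obtain
\begin{equation}\label{eq:subord}
\EE_\alpha(f)=\frac{\sin(\pi\alpha)}{\pi^2}\int_0^{+\infty}d\mu\,\mu^{\alpha-1}\DD_\mu(f),
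\end{equation}
both on $M$ and on $\Sph$, with their measures normalized to have mass $\pi$. By Theorem~\ref{thm:Riesz} and equimeasurability, $\DD_\mu(f^{*\eper})\leq\DD_\mu(f)$ for every $\mu>0$. For nonconstant $f$, equality holds exactly when $f=\phi_f\circ\psi$ with $\psi$ a plane wave. This proves $(i)$.

Let $H\subset\Sph$ be a half circle. Its Fourier series gives $\EE_{s/2}(\chi_H)=\frac2{\pi^2}\sum_{j\text{ odd}}j^{s-2}<+\infty$. If $\beta=1/2$, then $\chi_E$ is admissible and $(ii)$ follows from $(i)$. Otherwise, passing to the complement, we may assume that $\beta<1/2$. Lemma~\ref{lem:concave} and Theorem~\ref{thm:Riesz} yield
\[
\DD_\mu(\chi_E)\geq2\beta\,\II_\mu(\pi/2)\geq2\beta\,\DD_\mu(\chi_H)\quad\text{for all }\mu>0.
\]
As $\mu\downarrow0$, the first term tends to $\pi\beta(1-\beta)$ and the last one to $\pi\beta/2$, which is smaller. By \eqref{eq:subord}, the inequality in $(ii)$ holds and is strict in this case.
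\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:PS} and~\ref{thm:iso}]
Let $u=\sum_{\eta\in\Lambda^*}u_\eta e^{i\eta\cdot x}\in L^2(\T)$. By Parseval's identity,
\[
\big([u]^\Lambda_{W^{s,2}}\big)^2=|\T|\sum_{\eta\in\Lambda^*}|u_\eta|^2\int_{\R^n}dz\,\frac{|e^{i\eta\cdot z}-1|^2}{|z|^{n+2s}}=C_{n,s}|\T|\,\EE_s(u),
\]
where $C_{n,s}>0$ depends only on $n$ and $s$. In addition, $2\PP_s^\Lambda(E)=([\chi_E]^\Lambda_{W^{s/2,2}})^2$. By Lemma~\ref{lem:wave}, we have $\EE_s(u^{*\xi})=\EE_s(u^{*\eper})$, and the plane waves of $\T$ are the translates of $\cos(\xi'\cdot x)$ with $\xi'$ a shortest vector. Both theorems now follow from Theorem~\ref{thm:frac} with $M=\T$, the case of constant $u$ being trivial.
\end{proof}

\begin{remark}{\em
As in \cite{CM}, one has the coarea formula $[u]^\Lambda_{W^{s,1}}=2\int_\R dz\,\PP_s^\Lambda(\{u>z\})$. Applying \eqref{eq:iso} to each superlevel set, we obtain the Poincar\'e inequality
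\[
[u]^\Lambda_{W^{s,1}}\geq\frac{4\PP_s^\Lambda(\Sigma_\xi)}{|\T|}\min_{c\in\R}\int_\T dx\,|u-c|\quad\text{for all }u\in L^1(\T).
\]
No hypothesis on the distribution of $u$ is needed here. The constant is optimal for every lattice, since equality holds for $u=\chi_{\Sigma_\xi}$.}
\end{remark}

\section{P\'olya's inequality in convex domains}\label{sec:Polya}

We finally carry out the argument of Section~\ref{sec:key} with Dirichlet boundary conditions. Lemma~\ref{lem:grad} is replaced by a classical estimate of Payne and Stakgold; see \cite[Chapter 5]{Sperb}. It states that if $\Omega$ is a smooth bounded domain with nonnegative mean curvature, $g\leq0$ is smooth, and $v>0$ solves $\Delta v=g(v)$ in $\Omega$ with $v=0$ on $\partial\Omega$, then
\begin{equation}\label{eq:Payne}
|\nabla v|^2\leq-2\int_v^{\max v}g\quad\text{in }\Omega.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:Polya}]
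The three quantities in the statement are continuous under Hausdorff convergence of convex bodies. We may thus assume that $\Omega$ is smooth with nonnegative mean curvature and, by scaling, that $\lambda_D(\Omega)=1$. Let $m$ now be the multiple of the Lebesgue measure with $m(\Omega)=\pi/2$. For $u\in H^1_0(\Omega)$, let $r_u(z):=m(\{u<z\})$ and let $u^*$ be the nondecreasing rearrangement of $u_+$ on $(0,\pi/2)$. For Lipschitz $\gamma$ with $\gamma(\pi/2)=0$, set
\[
L_\gamma(u):=\int_0^{+\infty}dz\,\gamma(r_u(z))=-\int_0^{\pi/2}dt\,\gamma'u^*.
\]
We define $R_N(T)$ as in Section~\ref{sec:key}, with $H^1_0(\Omega)$ in place of $H^1(M)$. As in \eqref{eq:Poincare}, we have $R_N(\pi/2)\leq\pi/4=\sigma(\pi/2)$.

We now follow the proof of Theorem~\ref{thm:key}. In Step 1, the integrals defining $L^\epsilon$ and $g_\epsilon$ are taken over $z>0$. Since $\gamma^\epsilon$ is nonincreasing in $[0,\pi/2]$, we have $g_\epsilon\leq0$, and hence $v_\epsilon>0$ for small $\epsilon$. The functions $v_\epsilon$ converge in $C^1(\overline\Omega)$ along a sequence, and we pass to the limit in \eqref{eq:Payne}. This gives a maximizer $v$ with range $[0,b]$ such that $|\nabla v|^2\leq Q(v)$, where $Q'=2\gamma_T'\circ r_v$ and $Q(b)=0$.

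Step 2 applies on $[0,S]$ with $h=0$, taking $G(0)=0$. If $q>0$, then \eqref{eq:y} shows that $y$ is nonincreasing, and we do not need Lemma~\ref{lem:1d}. Indeed, since $Q(b_1)=A_+$,
\[
\int_0^Sdv^*\cos t=\int_0^Sdt\,\frac{\theta\cos^2t}{y^2}\leq\frac{\sigma(S)}{y(S)^2}=\frac{\sigma(S)}{\cos^2S}A_+.
\]
If $q\equiv0$ the left hand side vanishes. In both cases $R_N(T)\leq B_N(T)A_+$. As in Step 4, $R_N'(T)\geq A_+$ for almost every $T$, and thus $\limsup_NR_N(T)\leq\sigma(T)$. Step 5, with $G_T(0)=0$, then gives
\[
2L_\gamma(u)\leq\int_\Omega dm\,|\nabla u|^2+\int_0^{\pi/2}dt\,\gamma^2
\]
for all nonnegative $u\in C^1(\overline\Omega)$ vanishing on $\partial\Omega$, and all Lipschitz weights $\gamma$ as in Theorem~\ref{thm:key}.

We choose $\gamma(t)=\pi/2-t$. This is allowed because $x/\sin x$ is increasing in $(0,\pi/2)$ and tends to $1$ as $x\downarrow0$. For this weight $L_\gamma(u)=\int_\Omega dm\,u$, and therefore
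\[
\int_\Omega dm\,\big(2u-|\nabla u|^2\big)\leq\frac13\Big(\frac\pi2\Big)^3=\frac{\pi^2}{12}\,m(\Omega).
\]
Taking for $u$ the torsion function of $\Omega$ we obtain the inequality. Its optimality is shown by the boxes $(0,1)\times(0,\ell)^{n-1}$, for which $\lambda_D\to\pi^2$ and $\Tor/|\Omega|\to1/12$ as $\ell\uparrow+\infty$.
\end{proof}

\end{document}
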